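\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks]{hyperref}
\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[df]{Theorem}
\newtheorem{pp}[df]{Proposition}
\newtheorem{co}[df]{Corollary}
\newtheorem{lm}[df]{Lemma}
\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\MM}{\mathcal M}
\newcommand{\D}{\mathbb D}
\newcommand{\BB}{\mathbb B}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Dom}{\mathrm{Dom}}
\newcommand{\bk}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\title{Finite index and $C_1$-cofiniteness\\ for representations of conformal nets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
A sector of a chiral conformal field theory can be finite in the sense of Jones, as a representation of finite index of a conformal net, or in the sense of Nahm, as a $C_1$-cofinite module of a vertex operator algebra. We identify these two notions without assuming rationality.

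Let $\A$ be any conformal net, and let $V$ be its VOA. We show that a representation whose $V$-module $W$ is $C_1$-cofinite has finite index, and that its statistical dimension is at most $\dim W/C_1(W)$. Conversely, a representation of finite index has finite-dimensional $L_0$-eigenspaces, and it is $C_1$-cofinite if $V$ is finitely strongly generated. We also show that removing this hypothesis is equivalent to proving that it always holds.

As applications, we obtain an algebraic criterion for a subnet to have finite index, and we prove that every non-vacuum sector of a Virasoro net with $c>1$ has infinite index.
\end{abstract}

\section{Introduction}

\subsubsection*{Backgrounds}

The passage from unitary vertex operator algebras (VOAs) to conformal nets was set up in \cite{CKLW18}, and \cite{Gui21} developed a method for matching their representation categories. For rational theories this matching is now complete. After many families had been treated in \cite{Gui21,Gui20,Ten24}, it was proved in \cite{OAI26} that every simple unitary strongly rational VOA generates a completely rational net, whose finite-index sectors form the same braided tensor category as its modules. In the other direction, Henriques and Tener showed that every conformal net $\A$ comes from a unitary VOA $V$, and that a representation of $\A$ with finite-dimensional $L_0$-eigenspaces comes from a $V$-module \cite{HT25,HT26a,HT26b}.

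A non-rational theory can have sectors with infinite or continuous fusion rules. Each formalism has its own way of selecting the sectors that behave as in a rational theory. For nets one asks for finite Jones index, which amounts to finite statistics and to the existence of a dual \cite{Lon89}. For VOAs one asks for Nahm's quasi-rationality \cite{Nah94}, now called $C_1$-cofiniteness \cite{Li99}. This condition produces the differential equations for correlation functions \cite{Hua05}, and the $C_1$-cofinite modules of any VOA form a braided tensor category \cite{Hua25}. So the comparison of the two formalisms beyond rationality starts with three questions:
\begin{enumerate}
\item Does a representation of finite index come from a $V$-module with finite-dimensional weight spaces?
\item Is this module $C_1$-cofinite?
\item Does $C_1$-cofiniteness imply finite index?
\end{enumerate}
To our knowledge, the answers were known only for strongly rational VOAs and for particular models, such as the Virasoro net with $c=1$ \cite{Reh94,Car03,Xu05}. For the Virasoro nets with $c>1$, Carpi proved infinite index when $h\geq (c-1)/24$ and $c$ lies in a set containing $[2,\infty)$ \cite{Car04}.

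\subsubsection*{Finite index and $C_1$-cofiniteness}

We answer questions 1 and 3 affirmatively for every conformal net. We answer question 2 affirmatively whenever $V$ is finitely strongly generated. This covers the Heisenberg, affine, lattice and Virasoro VOAs, the $W$-algebras, and their tensor products. It also covers their finite orbifolds \cite{Rie26}. For such theories our main result (theorem \ref{main}) reads
\[
\text{finite Jones index}\iff\text{$C_1$-cofinite},\qquad\qquad \text{Index}\leq\big(\dim W/C_1(W)\big)^2 .
\]
Neither rationality nor strong additivity is assumed. The hypothesis on generators belongs to the problem: $V$ is finitely strongly generated if and only if question 2 has a positive answer for the flip orbifold of $\A\otimes\A$ (proposition \ref{necessary}).

\subsubsection*{Removing a charge at high energy}

Suppose that $W$ contains a quasi-primary unit vector $w$ of large weight $n$ which is orthogonal to $C_1(W)$. We move $w$ to the vacuum sector by a unitary intertwiner localized in an interval of length about $n^{-1/2}$, and estimate the energy of the result in two ways. The Pimsner--Popa inequality and a local energy bound show that this energy is $n+O(\sqrt n)$. Orthogonality to $C_1(W)$ shows that it exceeds $(1+\varepsilon)n$, up to a negligible error. So no such $w$ exists. Applying this to the tensor square of the net gives $C_1$-cofiniteness.

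The analytic input is the boundedness of the pair-of-pants operators in the vacuum sector \cite{HT26a}. We carry it to other sectors with the diffeomorphisms used to prove quantum energy inequalities \cite{FH05}. The relation between $\Delta^{1/4}$ and $L_0$ in lemma \ref{expand} is of the kind found in \cite{BDL07}.

\subsubsection*{Ward identities and moderate growth}

For question 3 we work in the Connes categorical extension of \cite{Gui21}. We shrink its bounded charged operators to points, in the spirit of \cite{FJ96}, and prove the Ward identities inside the Connes fusion product $\HH^{\boxtimes N}$. Nahm's counting argument then shows that $\dim\End(\HH^{\boxtimes N})$ grows at most exponentially. On the other hand, infinite index forces $N!$ braid operators to be linearly independent. This idea goes back to the analysis of infinite statistics in \cite{DHR71}, and its categorical form is the rigidity criterion of \cite{EP24,McR26}. To use it without strong additivity we employ the dilation-invariant weights of \cite{Lon97,BCL98}.

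\subsubsection*{Outline of the paper}

In chapter 2 we expand localized operators in point insertions and prove the local energy bound. Chapter 3 answers questions 1 and 2, and chapter 4 answers question 3. Chapter 5 assembles the main theorem and gives applications.\\

\noindent\emph{Note.} We compare the objects of the two finite tensor theories, and not their associators. We also do not decide whether the VOA of every conformal net is finitely strongly generated.

\section{Local operators and point insertions}

\subsection{Conformal nets, VOAs, and their representations}

Let $\A$ be a conformal net in the sense of \cite{Gui21} section 2.1, with vacuum sector $\HH_0$, vacuum vector $\Omega$ and central charge $c$. For an open interval $J$ we write $J^c$ for the interior of its complement. Inner products are linear in the first variable.

Every representation $(\HH,\pi)$ is separable. It carries a unitary representation $U$ of the universal cover of the M\"obius group, which commutes with intertwiners and satisfies $L_0\geq0$ (\cite{Gui21} theorem 2.2 and corollary 2.6, \cite{Wei06}). If $\HH$ is irreducible then $e^{2\pi iL_0}$ is a scalar. So $\HH$ is the completion of the sum $W=\bigoplus_{n\in h+\mathbb Z_{\geq 0}}W(n)$ of the $L_0$-eigenspaces, where $h\geq 0$. We write $\xi(n)$ for the component of $\xi$ in $W(n)$.

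For a smooth real vector field $f$, let $T(f)$ be the smeared stress-energy tensor, which generates the flow of $f$. In an irreducible representation, $W$ is a unitary Virasoro module and a core for each $T(f)$. If $f$ is supported in $J$, then $T(f)$ is the image under $\pi$ of the corresponding vacuum operator, which is affiliated with $\A(J)$ \cite{Car04,Wei06}.

We call a representation \textbf{ordinary} if $L_0$ has compact resolvent.

\begin{thm}[\cite{HT25} theorems A and C, \cite{HT26a} theorem B, \cite{HT26b} theorem 5.10]\label{HT}
The vacuum sector is ordinary. Its finite-energy vectors form a strongly local unitary VOA $V$, and $\A$ is the net generated by the closed smeared fields $\overline{Y(v,f)}$. The finite-energy vectors $W$ of any ordinary representation form a unitary $V$-module, and $\pi$ maps the closed smeared fields of $V$ to those of $W$.
\end{thm}

We write $Y(a,z)=\sum_l a_{(l)}z^{-l-1}$ on every module.

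\begin{df}
Let $C_1(W)$ be the span of the vectors $a_{(-1)}u$, where $u\in W$ and $a\in V(d)$ with $d\geq1$. A representation is \textbf{$C_1$-cofinite} if it is ordinary and $\dim W/C_1(W)<\infty$. The VOA $V$ is \textbf{finitely strongly generated} if it is spanned by the vectors $a^1_{(-j_1)}\cdots a^r_{(-j_r)}\Omega$, where $j_i\geq 1$ and the $a^i$ range over a finite set of homogeneous vectors of positive weight.
\end{df}

The \textbf{index} of $\HH$ is the minimal index of $\pi(\A(J))\subset\pi(\A(J^c))'$. It does not depend on $J$, and it is the square of the statistical dimension $d(\HH)$ \cite{Lon89}. If it is finite, the minimal conditional expectation $E$ satisfies the Pimsner--Popa inequality \cite{PP86,Lon89}
\begin{equation}\label{PP}
y\leq d(\HH)^2E(y)\qquad(0\leq y\in\pi(\A(J^c))').
\end{equation}

Let $\HH(J)=\Hom_{\A(J^c)}(\HH_0,\HH)\Omega$ be the dense space of $J$-bounded vectors, and let $Z(\xi)$ be the intertwiner with $Z(\xi)\Omega=\xi$. Let $\boxtimes$ be Connes fusion and $\BB$ its braiding. Fix an arg function on $J$. By \cite{Gui21} theorems 3.4, 3.5 and proposition 3.7, each $\xi\in\HH(J)$ gives bounded operators $L(\xi):\KK\to\HH\boxtimes\KK$ and $R(\xi)=\BB L(\xi):\KK\to\KK\boxtimes\HH$ with the following properties.
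\begin{enumerate}
\item[(L1)] They are natural in $\KK$, intertwine $\A(J^c)$, and equal $Z(\xi)$ on $\HH_0$. Moreover $L(\eta)^*L(\xi)=\pi(Z(\eta)^*Z(\xi))$ for $\xi,\eta\in\HH(J)$. The ranges of the $L(\xi)$ span a dense subspace, and so do those of the $R(\xi)$.
\item[(L2)] If $\xi$ is localized anticlockwise to $\eta$, then $L(\xi)$ commutes with $R(\eta)$ and $R(\eta)^*$. If the two intervals also lie in a common arg-valued interval, then $L(\xi)L(\eta)=(\BB\otimes1)L(\eta)L(\xi)$.
\item[(L3)] $U(g)L(\xi)U(g)^*=L(U(g)\xi)$ for $g$ in the cover of the M\"obius group.
\end{enumerate}

\subsection{Bounded vectors as point insertions}

Let $\HH$ be irreducible, and let $\D$ be the open unit disc. For a complex M\"obius transformation $g$ with $g(0)\in\D$ and $u\in W$, the vector
\[
U(g)u=e^{g(0)L_{-1}}\,g'(0)^{L_0}\,e^{g''(0)L_1/2g'(0)}\,u
\]
lies in $\HH$ and depends holomorphically on $g$. Branches of $g'(0)^{L_0}$ are always chosen by continuity. If $g(\D)\subset\D$, then $U(g)$ extends to an injective contraction, and $U(g)U(g_1)u=U(gg_1)u$. This is the holomorphic extension of $U$ to the compression semigroup \cite{Ols81}.

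Set $\kappa(z)=(1+z)/(1-z)$. We identify $s\in\mathbb R\cup\{\infty\}$ with $\kappa(is)\in S^1$, so that the upper half-plane corresponds to $\D$. Let $P\geq 0$ be the generator of the translations of $s$, and let $m_\delta$ be the dilation $s\mapsto\delta s$. For vectors and operators we write
\[
\xi_\delta=U(m_\delta)\xi,\qquad S_\delta=U(m_\delta)SU(m_\delta)^* .
\]
From now on, $I$ is the interval $-1<s<1$, that is, the right half circle.

Let $\lambda_t$ be the one-parameter M\"obius group preserving $I$, parametrized so that $U(\lambda_t)$ is the modular group of $(\A(I),\Omega)$ on $\HH_0$. Define $\Delta$ on $\HH$ by $\Delta^{it}=U(\lambda_t)$. For imaginary $t$ the map $\lambda_t$ is a rotation about $\pm i$, and $\lambda_{i/4}=\kappa$. We also use the automorphism
\[
G=U(\kappa-1)=2^{L_0}e^{L_1}
\]
of $W$. Since $\kappa-1$ maps $\frac13\D$ into $\D$, and its inverse maps $\D$ into $\D$, we have
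\begin{equation}\label{Gbound}
\|Gu\|\leq3^k\|u\|,\qquad\|G^{-1}u\|\leq\|u\|\qquad(u\in W(k)).
\end{equation}

\begin{lm}\label{expand}
Let $\xi\in\Dom(\Delta^{1/4})$ and $\zeta=\Delta^{1/4}\xi$.\\
(a) If $g$ maps $\D\cup\kappa(\D)$ into $\D$, then $U(g)\xi=U(g\kappa)\zeta$.\\
(b) If $0<\delta<\epsilon<1$ and $0<|z|\leq(1-\epsilon)/(1+\epsilon)$, then
\begin{equation}\label{exp}
z^{L_0}\xi_\delta=\sum_k\delta^k\,e^{zL_{-1}}z^{L_0}G\zeta(k),
\end{equation}
and the $k$-th term has norm at most $(\delta/\epsilon)^k\|\zeta\|$.
\end{lm}

\begin{proof}
For real $t$ we have $U(g\lambda_t)\Delta^{-it}\xi=U(g)\xi$. If $0\leq\mathrm{Im}\,t\leq\frac14$ then $\lambda_t(\D)\subset\D\cup\kappa(\D)$. So the left side is continuous on this strip and holomorphic inside, hence constant. Setting $t=i/4$ proves (a).

For (b) take $g=z\cdot m_\delta$. Then $g\kappa$ is the map $w\mapsto z\kappa(\delta w)$. So $U(g\kappa)$ is $(\delta/\epsilon)^{L_0}$ followed by the contraction $U(w\mapsto z\kappa(\epsilon w))$. Finally, $U(z\kappa)=e^{zL_{-1}}z^{L_0}G$ on $W$.
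\end{proof}

We call a vector \textbf{regular} if it lies in $\HH(I)\cap\Dom(\Delta^{1/4})$. Let $S\in\Hom_{\A(I^c)}(\HH_0,\HH)$. Averaging $\Delta^{it}S\Delta^{-it}$ against narrow Gaussians shows that $S$ is a bounded $*$-strong limit of operators $Z(\xi)$ with $\xi$ regular. Averaging against one fixed Gaussian shows that the vectors $\Delta^{1/4}\xi$, with $\xi$ regular, are dense in $\HH$. So if $\HH$ is ordinary, every vector of $W(k)$ occurs as $\zeta(k)$ for some regular $\xi$.

In the vacuum sector, $x\Omega$ is regular for every $x\in\A(I)$, and
\begin{equation}\label{quarter}
\|\Delta^{1/4}x\Omega\|^2\leq\|x\Omega\|\,\|x^*\Omega\| .
\end{equation}

\subsection{A local energy bound}

We need one more result of Henriques and Tener. Given operators $x_1,\dots,x_n$ of the net on disjoint intervals in a closed disc $D$, they define a vector $|x_1\cdots x_n\rangle_D$ in the vacuum sector $\HH_0(D)$ (\cite{HT25} section 5). The empty list gives the vacuum vector, and an operator localized on $\partial D$ acts by adding itself to the list. For an inclusion of round discs $D'\subset D$, the corresponding contraction $U(g)$ sends $|x_1\cdots x_n\rangle_{D'}$ to $|x_1\cdots x_n\rangle_D$. By \cite{HT26a} theorem A, if $D',D''\subset D$ are disjoint closed discs, which may touch $\partial D$, there is a \emph{bounded} operator $\mathcal Y:\HH_0(D')\otimes\HH_0(D'')\to\HH_0(D)$ with
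\begin{equation}\label{pants}
\mathcal Y(|y\rangle_{D'}\otimes|x\rangle_{D''})=|y\,x\rangle_D .
\end{equation}

In the next proposition a function $f(s)$ stands for the vector field $f\partial_s$, so that $P=T(1)$.

\begin{pp}\label{local}
There is a constant $C$ such that the following holds for every irreducible representation and every $x\in\A(I)$.\\
(a) Let $g\in C_c^\infty(\mathbb R)$ satisfy $0\leq g\leq1$ and $g=1$ on $[-1,1]$. There is a number $0\leq c_g\leq\frac c{12\pi}\int g'^2$ such that $H=T(g^2)+c_g$ is positive and
\[
\|e^{-3H}\pi(x)e^{-3H}\|\leq C\|\Delta^{1/4}x\Omega\| .
\]
(b) The same inequality holds with $P$ in place of $H$.
\end{pp}

\begin{proof}
Step 1. We prove (b) in the vacuum sector. Let $D_a=\{\mathrm{Im}\,s\geq a\}\cup\{\infty\}$, and identify $\HH_0(D_a)$ with $\HH_0$ by translation. The inclusion $D_a\subset D_{a-3}$ then induces $e^{-3P}$. Apply \eqref{pants} to $D=D_{-3}$, $D'=D_3$ and $D''=\{|s|\leq2\}$. For $y$ localized in a bounded interval of $\partial D_3$ we get
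\[
e^{-3P}xe^{-3P}y\Omega=|y\,x\rangle_{D_{-3}}=\mathcal Y(y\Omega\otimes|x\rangle_{D''}).
\]
The inclusion $D''\subset D_{-3}$ sends $|x\rangle_{D''}$ to $e^{-3P}x\Omega$. By lemma \ref{expand}(a) and injectivity, $|x\rangle_{D''}=2^{-L_0}\Delta^{1/4}x\Omega$ in the coordinate $is/2$. So (b) holds on $\HH_0$ with $C=\|\mathcal Y\|$.

Step 2. We prove (a). Choose $k\geq0$ in $C_c^\infty(\mathbb R)$ with $\int k=1$ and with support disjoint from that of $g$. For $\lambda>1$ set
\[
q=g^2+\lambda^{-1}(1-g^2),\qquad b=\int\Big(1-\frac1{\lambda q}\Big)ds,\qquad \gamma(s)=\int_0^s\Big(\frac1q+\lambda bk\Big).
\]
Then $b$ lies between $0$ and the length of $\mathrm{supp}\,g$, and $\int(\gamma'-\lambda)=0$. So $\gamma$ agrees with a single affine map near both ends of the line. It is therefore a smooth diffeomorphism of $S^1$, and it fixes $I$ pointwise. Put
\[
f_\lambda=\frac1{\gamma'}=g^2+\lambda^{-1}\frac{1-g^2}{1+bk}.
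\]
If $U_\lambda$ implements $\gamma$ on $\HH_0$, the transformation law of the stress-energy tensor \cite{FH05} gives
\[
H_\lambda:=U_\lambda^*PU_\lambda=T(f_\lambda)+c_\lambda,\qquad c_\lambda=\frac c{12\pi}\int\big((\sqrt{f_\lambda})'\big)^2\leq\frac c{12\pi}\int g'^2+O(\lambda^{-1}).
\]
Since $U_\lambda$ commutes with $x$, step 1 gives the bound for $H_\lambda$.

As $\lambda\to\infty$, we have $f_\lambda\to g^2$ in the smooth topology of vector fields on $S^1$. Pass to a subsequence along which $c_\lambda$ converges, and call the limit $c_g$. Then $H_\lambda\to H$ on a core. Hence $H\geq0$ and $e^{-3H_\lambda}\to e^{-3H}$ strongly. This proves (a) on $\HH_0$. The operator $e^{-3H}xe^{-3H}$ lies in a local algebra, so applying $\pi$ proves (a) in general.

Step 3. Apply (a) to $g_R(s)=g(s/R)$ and let $R\to\infty$. Then $c_{g_R}=O(R^{-1})$. In the angular coordinate, the field $(1-g_R^2)\partial_s$ is supported in an arc of length $O(R^{-1})$ and has bounded $C^2$-norm, because $\partial_s$ has a double zero at $\infty$. So it tends to $0$ in the Sobolev space of order $2$. For $u\in W$ we have $\|L_ju\|^2=O(1+|j|^3)$, and therefore $T(g_R^2)u\to Pu$. Now (b) follows by strong convergence as before.
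\end{proof}

\begin{pp}\label{wormfield}
Let $\HH$ be irreducible and ordinary, and let $0<r<1$. There are $0<\epsilon<1$ and $C$ such that
\begin{equation}\label{structure}
\|r^{L_0}Y(a,1)r^{L_0}\|\leq C\epsilon^{-m}\|a\|\qquad(a\in V(m)).
\end{equation}
Moreover, for $x\in\A(I)$, $v=\Delta^{1/4}x\Omega$ and $0<\delta<\epsilon$,
\begin{equation}\label{wf}
r^{L_0}\pi(x_\delta)r^{L_0}=\sum_m\delta^m\,r^{L_0}Y(Gv(m),1)r^{L_0},
\end{equation}
and the $m$-th term has norm at most $C(\delta/\epsilon)^m\|v\|$.
\end{pp}

\begin{proof}
Choose $\epsilon$ so that $\{\mathrm{Im}\,s>3\epsilon\}$ contains $r\D$. Then $r^{L_0}$ is a contraction followed by $e^{-3\epsilon P}$. By proposition \ref{local}(b) and dilation covariance, there is a bounded linear map $\beta:\HH_0\to B(\HH)$ with
\[
\beta(\Delta^{1/4}x\Omega)=r^{L_0}\pi(x_\epsilon)r^{L_0}\qquad(x\in\A(I)).
\]
We claim that
\begin{equation}\label{beta}
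\beta(\epsilon^{-L_0}G^{-1}a)=r^{L_0}Y(a,1)r^{L_0}\qquad(a\in V).
\end{equation}

Let $f$ be supported in $m_\epsilon I$, and set $X=\overline{Y(a,f)}$. Its truncations $X_j=X\,1_{[0,j]}(|X|)$ lie in $\A(m_\epsilon I)$. They satisfy $X_j\Omega\to X\Omega$ and $X_j^*\Omega\to X^*\Omega$. By theorem \ref{HT}, also $\pi(X_j)u\to Y(a,f)u$ for $u\in W$. So by \eqref{quarter}, the vector $v_f=\Delta^{1/4}U(m_\epsilon)^*X\Omega$ exists, and $\beta(v_f)=r^{L_0}Y(a,f)r^{L_0}$ on $W$.

Let $g_z$ be the map $w\mapsto\epsilon^{-1}\kappa^{-1}(z+w)$. Lemma \ref{expand}(a) and injectivity give $v_f=\frac1{2\pi i}\oint f(z)U(g_z)a\,dz$. When $f\,dz/2\pi i$ tends to the point mass at $1$, this tends to $U(g_1)a=\epsilon^{-L_0}G^{-1}a$. This proves \eqref{beta}, and \eqref{structure} follows from \eqref{Gbound}.

In the same way, lemma \ref{expand} and injectivity give $\Delta^{1/4}x_{\delta/\epsilon}\Omega=(\delta/\epsilon)^{L_0}v$. Applying $\beta$ gives \eqref{wf}.
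\end{proof}

\section{From finite index to $C_1$-cofiniteness}

\subsection{Energy transfer}

In this section $\HH$ is irreducible and has finite index. Fix $B>0$. We call $(w,n,\delta)$ \textbf{admissible} if $w\in W(n)$ is a unit vector, $0<\delta\leq1$, and $n\delta^2\leq B$.

\begin{lm}\label{uniform}
Let $S^j\in\Hom_{\A(I^c)}(\HH_0,\HH)$ be a bounded sequence with $(S^j)^*\to0$ strongly. Then $\|(S^j_\delta)^*w\|\to0$, uniformly over admissible triples.
\end{lm}

\begin{proof}
Fix $g$ and $H$ as in proposition \ref{local}(a), and put $\psi=U(m_\delta)^*w$. Conjugation by $U(m_\delta)$ sends $T(g^2)$ to $T(f)$, where $f(s)=\delta g(s/\delta)^2$. Since $w$ is an eigenvector of $L_0$, only the constant Fourier coefficient of $f\partial_s$ contributes to $\bk{T(f)w|w}$. Hence
\[
\bk{H\psi|\psi}=c_g+\frac n{2\pi}\int f\Big(\frac{d\theta}{ds}\Big)^2ds\leq c_g+\frac2\pi\, n\delta^2\int g^2\leq B',
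\]
where $B'$ depends only on $B$ and $g$.

By \eqref{PP}, $S^j(S^j)^*\leq\pi(x_j)$ for a bounded sequence of positive $x_j\in\A(I)$ which tends to $0$ $\sigma$-weakly. Then $x_j\Omega\to0$, so $\Delta^{1/4}x_j\Omega\to0$ by \eqref{quarter}. Split $\psi$ by the spectral projection $1_{[0,R]}(H)$. Chebyshev's inequality and proposition \ref{local}(a) give
\[
\|(S^j)^*\psi\|\leq\|\pi(x_j)^{1/2}\psi\|\leq\big(\|x_j\|B'/R\big)^{1/2}+e^{3R}\big(C\|\Delta^{1/4}x_j\Omega\|\big)^{1/2}.
\]
Let $j\to\infty$ and then $R\to\infty$. Since $\|(S^j_\delta)^*w\|=\|(S^j)^*\psi\|$, the lemma follows.
\end{proof}

As the local algebras are type III factors, we may fix a \emph{unitary} $S:\HH_0\to\HH$ which intertwines $\A((m_{1/2}I)^c)$.

\begin{lm}\label{transfer}
For every $\varepsilon>0$ there is $R$ such that every admissible triple satisfies
\[
\big\|1_{\{|L_0-n|>R/\delta\}}S_\delta^*w\big\|\leq\varepsilon .
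\]
\end{lm}

\begin{proof}
Let $g=m_\delta^{-1}\circ e^{it\delta}\circ m_\delta$, where $e^{it\delta}$ denotes a rotation. This is the time $t$ flow of $\frac12(1+\delta^2s^2)\partial_s$. So $g\to1$ as $t\to0$, uniformly in $\delta\leq1$. For $g$ near $1$, the operator $S^g=U(g)SU(g)^*$ intertwines $\A(I^c)$, and $(S^g)^*\to S^*$ strongly as $g\to1$. Moreover $(S^g_\delta)^*w=e^{it\delta(L_0-n)}S_\delta^*w$. By lemma \ref{uniform} there is $t_0>0$ such that
\[
\|(e^{it\delta(L_0-n)}-1)S_\delta^*w\|\leq\varepsilon/2\qquad(|t|\leq t_0)
\]
for all admissible triples. Average over $t\in[-t_0,t_0]$. As $|\sin u/u|\leq\frac12$ for $|u|\geq2$, we may take $R=2/t_0$.
\end{proof}

\begin{thm}\label{ordinary}
Every irreducible representation of finite index is ordinary.
\end{thm}

\begin{proof}
Fix $n$, and apply lemma \ref{transfer} with $\delta=1$ and $B=n+1$. The bounded spectral subspaces of $L_0$ on $\HH_0$ are finite-dimensional. So the isometry $S^*$ maps the unit sphere of $W(n)$ onto a totally bounded set. Hence $\dim W(n)<\infty$.
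\end{proof}

\subsection{Vectors orthogonal to $C_1(W)$}

In this section $\HH$ is irreducible and ordinary, and $V$ is strongly generated by vectors of weight at most $d_0$. Set $\vartheta=1-1/d_0$, so that $0\leq\vartheta<1$.

\begin{lm}\label{depth}
Let $v\in V(m)$. A mode of $v$ which raises the weight by more than $\vartheta m$ maps $W$ into $C_1(W)$.
\end{lm}

\begin{proof}
We use induction on $m$. For $m=0$ such a mode is zero. Otherwise we may assume $v=a_{(-j)}v'$, where $j\geq1$, $a$ is a generator of weight $d$, and $v'$ has weight $m'\leq m-d$.

By the normally ordered product formula, a mode of $v$ is a locally finite combination of operators $a_{(-i)}v'_{(l)}$ with $i\geq1$ and $v'_{(l)}a_{(i)}$ with $i\geq0$. The former map into $C_1(W)$, because $a_{(-i)}$ is a multiple of $(L_{-1}^{i-1}a)_{(-1)}$. In the latter, $a_{(i)}$ raises the weight by at most $d-1\leq\vartheta d$. So $v'_{(l)}$ raises it by more than $\vartheta m'$, and the induction hypothesis applies.
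\end{proof}

\begin{pp}\label{upper}
Let $\xi$ be regular. There is a constant $C$ with the following property. If $w\in W(n)$ is a unit vector with $w\perp C_1(W)$ and $L_1w=0$, then for all unit vectors $v\in V(m)$ and all $0<\delta\leq\frac1{12}$,
\[
|\bk{Z(\xi_\delta)v|w}|\leq C^{n+m+1}(6\delta)^{n-\vartheta m}.
\]
\end{pp}

\begin{proof}
Consider the two series
\[
F_{\rm in}(z)=\bk{Z(\xi_\delta)e^{zL_{-1}}v|w},\qquad F_{\rm out}(z)=\sum_k z^{n-k-m}\bk{Y(v,1)\xi_\delta(k)|w}.
\]
Their coefficients grow at most polynomially. For the second series this holds because the commutator formula bounds the norms of the adjoint modes of $v$ applied to $w$. So the series are holomorphic on $|z|<1$ and on $1<|z|<\infty$ respectively, and they have distributional boundary values.

Let $f$ be supported in $(m_\delta I)^c$. By theorem \ref{HT}, $\xi_\delta$ lies in the domain of $\overline{Y(v,f)}$ and $\overline{Y(v,f)}\xi_\delta=Z(\xi_\delta)Y(v,f)\Omega$. Pairing with $w$ shows that the two boundary values agree on $(m_\delta I)^c$. So the two series glue to a holomorphic function $F$ on the complement of the closure of $m_\delta I$ in $\mathbb C$, and $F(0)=\bk{Z(\xi_\delta)v|w}$.

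Put $\zeta=\Delta^{1/4}\xi$ and $\eta=\sum_k\delta^kG\zeta(k)$. By \eqref{Gbound}, $\|\eta(l)\|\leq2(3\delta)^l\|\zeta\|$. Taking homogeneous components in \eqref{exp} gives $\xi_\delta=e^{L_{-1}}\eta$ in $\prod_kW(k)$. We now use the identity $Y(v,z)e^{L_{-1}}=e^{L_{-1}}Y(v,z-1)$ and the hypothesis $L_1w=0$. As Laurent series in $z^{-1}$,
\begin{equation}\label{recentre}
F(z)=\sum_l(z-1)^{n-l-m}\bk{Y(v,1)\eta(l)|w}.
\end{equation}

By \eqref{structure} with $r=\frac12$, the $l$-th coefficient is at most $C_0^{m+1}2^{n}(6\delta)^l$, where $C_0$ depends only on $\HH$ and $\xi$. So the series converges on $|z-1|>6\delta$. This connected region avoids the closure of $m_\delta I$, so \eqref{recentre} holds throughout it, and in particular at $z=0$. By lemma \ref{depth}, the terms with $l<n-\vartheta m$ vanish. Summing the remaining terms gives the estimate.
\end{proof}

\subsection{The cofiniteness theorem}

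\begin{thm}\label{cofinite}
If $V$ is finitely strongly generated, then every irreducible representation of finite index is $C_1$-cofinite.
\end{thm}

\begin{proof}
By theorem \ref{ordinary}, $\HH$ is ordinary. The operator $L_{-1}$ preserves $C_1(W)$, since $[L_{-1},a_{(-1)}]=(L_{-1}a)_{(-1)}$. So $Q=W/C_1(W)$ is a graded $\mathbb C[L_{-1}]$-module.

Step 1. We show that $Q/L_{-1}Q$ is finite-dimensional. If not, then for arbitrarily large $n$ there are unit vectors $w\in W(n)$ with $w\perp C_1(W)$ and $L_1w=0$. Put $\delta=n^{-1/2}$, so that $(w,n,\delta)$ is admissible with $B=1$.

Let $S$ be the unitary of lemma \ref{transfer}. It is a bounded $*$-strong limit of operators $Z(\xi)$ with $\xi$ regular. So by lemma \ref{uniform} we can fix one regular $\xi$ such that $\|(S_\delta-Z(\xi_\delta))^*w\|\leq\frac14$ for all admissible triples. Lemma \ref{transfer} with $\varepsilon=\frac14$ then gives $R$, independent of $n$, with
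\[
\big\|1_{\{L_0\leq n+R\sqrt n\}}Z(\xi_\delta)^*w\big\|\geq\tfrac12 .
\]
For large $n$ we have $n+R\sqrt n\leq2n/(1+\vartheta)$. If $m\leq 2n/(1+\vartheta)$ then $n-\vartheta m\geq n(1-\vartheta)/(1+\vartheta)$. So by proposition \ref{upper}, the same norm is at most
\[
C_2^{\,n}\,(6n^{-1/2})^{n(1-\vartheta)/(1+\vartheta)}
\]
for some constant $C_2$. This tends to $0$, a contradiction.

Step 2. By step 1, $Q$ is a finitely generated graded $\mathbb C[L_{-1}]$-module. So $\dim Q(n)$ is eventually equal to a constant $\rho$.

Now consider the net $\A\otimes\A$. Its VOA is $V\otimes V$ \cite{CKLW18}, which is finitely strongly generated. The representation $\HH\otimes\HH$ is irreducible and has finite index, and its module is $W\otimes W$. From $(a\otimes b)_{(-1)}=\sum_ia_{(i)}\otimes b_{(-2-i)}$ we get
\[
C_1(W\otimes W)=C_1(W)\otimes W+W\otimes C_1(W).
\]
So step 1, applied to $\A\otimes\A$, shows that the graded dimensions of $Q\otimes Q$ are bounded. If $\rho>0$ they would grow linearly. Hence $\rho=0$, and $Q$ is finite-dimensional.
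\end{proof}

\section{From $C_1$-cofiniteness to finite index}

No hypothesis on the generators of $V$ is made in this chapter.

\subsection{Separate analyticity}

The domains $E\subset\widehat{\mathbb C}$ used below are discs, from which finitely many disjoint closed arcs may have been removed, or complements of finitely many such arcs. Let $A\subset E$ be a closed arc or a closed disc. Let $\omega_{A,E}$ be the function which is harmonic on $E\setminus A$, equals $0$ on $A$, and tends to $1$ at $\partial E$. It has two properties that we shall use:
\begin{itemize}
\item Its supremum on a compact subset of $E$ is less than $1$.
\item Let $E$ be a fixed disc centered at $0$, and let $A=[\sigma/2,\sigma]$ or $A=[-\sigma,\sigma]$. Then $\omega_{A,E}\to0$ uniformly on $\{|z|\leq\sigma\}$ as $\sigma\to0$.
\end{itemize}

\begin{thm}[Bernstein--Siciak cross theorem, see \cite{JP11} chapter 5]\label{cross}
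Let $f$ be a bounded function on $\bigcup_jA_1\times\cdots\times E_j\times\cdots\times A_n$, which is holomorphic in each variable $z_j\in E_j$ when the other variables lie in the sets $A_i$. Then $f$ extends holomorphically, with the same bound, to the set $\{\sum_j\omega_{A_j,E_j}(z_j)<1\}$.
\end{thm}

\begin{lm}\label{continue}
Let $E_0\subset E$ be a closed disc, let $E_1\subset E$ be compact, and let $h\geq0$ and $\delta'>0$. There are $0<\delta''<\delta'$ and $C$ with the following property.

Let $g(z,\delta)$, for $z\in E$ and $0<\delta<\delta'$, be holomorphic in $z$ and bounded by $1$. Suppose that for each $z\in E_0$, the function $\delta^{-h}g(z,\delta)$ extends holomorphically to $|\delta|<\delta'$ with bound $1$. Then $\delta^{-h}g$ extends holomorphically to a neighborhood of $E_1\times\{|\delta|\leq\delta''\}$, with bound $C$.
\end{lm}

\begin{proof}
Apply theorem \ref{cross} to $E_0\subset E$ and $[\delta''/2,\delta'']\subset\{|\delta|<\delta'\}$. Let $\omega_1,\omega_2$ be the two harmonic functions. For small $\delta''$, the set $\{\omega_1+\omega_2<1\}$ contains $E_1\times\{|\delta|\leq\delta''\}$.

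Fix any $0<\delta\leq\delta''$. The set $\{z:\omega_1(z)<1-\omega_2(\delta)\}$ is connected, by the maximum principle. The extension and $\delta^{-h}g$ are holomorphic on it and agree on $E_0$. So they are equal there.
\end{proof}

\subsection{Ward identities in Connes fusion products}

Let $\HH$ be irreducible and ordinary, with lowest weight $h$, and let $\MM=\HH^{\boxtimes N}$. We do not yet know that $\MM$ is ordinary, so we only let bounded operators act on it.

For $x$ in a local algebra, the function $\theta\mapsto e^{i\theta L_0}\pi(x)e^{-i\theta L_0}$ is $2\pi$-periodic. Each of its Fourier coefficients shifts $L_0$ by an integer. Let $\MM^\flat$ be the space of vectors of bounded energy in $\MM$ which are killed by all such coefficients that lower $L_0$.

A nonzero subrepresentation of $\MM$ whose spectrum has infimum $h_0$ meets $\MM^\flat$ in at least its spectral subspace for $[h_0,h_0+1)$, which is nonzero. Therefore $\End_\A(\MM)$ acts faithfully on $\MM^\flat$, and
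\begin{equation}\label{faithful}
\dim\End_\A(\MM)\leq(\dim\MM^\flat)^2 .
\end{equation}

Fix angles $\frac\pi2>\alpha_1>\dots>\alpha_N>-\frac\pi2$. Choose $\rho>0$ so small that the closed discs $B_j=\{|z-e^{i\alpha_j}|\leq10\rho\}$ are disjoint and avoid $0$. Set
\[
\Gamma_j=\{e^{i\theta}:|\theta-\alpha_j|\leq5\rho\},\qquad\Sigma=\widehat{\mathbb C}\setminus\bigcup_j\mathrm{int}\,B_j .
\]
Fix a closed arc $A_0\subset S^1$ disjoint from all $B_j$.

For regular $\xi^1,\dots,\xi^N\in\HH(I)$, for $x\in\A(I)$ and for $y\in\MM^\flat$, define
\begin{gather*}
\Psi=L(e^{i\theta_1L_0}\xi^1_{\delta_1})\cdots L(e^{i\theta_NL_0}\xi^N_{\delta_N})\Omega,\qquad X=e^{i\theta_0L_0}\pi(x_{\delta_0})e^{-i\theta_0L_0},\\
f=\bk{X\Psi|y}.
\end{gather*}
We write $z=e^{i\theta_0}$ and $z_j=e^{i\theta_j}$. We say that the variables are \textbf{real} if $z\in A_0$, $\theta_j\in(\alpha_j-\rho,\alpha_j+\rho)$, and all $\delta_j\in(0,\rho)$. In this case the $N+1$ intervals of localization are disjoint.

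By (L2), for each $j\geq1$ we can write $\Psi$ in two ways:
\begin{equation}\label{twoways}
\Psi=R_j\,e^{i\theta_jL_0}\xi^j_{\delta_j}=b_j\,L(e^{i\theta_jL_0}\xi^j_{\delta_j})\,\Psi_j .
\end{equation}
Here $R_j:\HH\to\MM$ is the product of the operators $L$ with index less than $j$ and the operators $R$ with index greater than $j$. The vector $\Psi_j$ is obtained from $\Psi$ by omitting the $j$-th factor, and $b_j$ is a braid operator. None of $R_j,b_j,\Psi_j$ depends on $\theta_j$ or $\delta_j$.

\begin{lm}\label{joint}
There is $\sigma>0$, independent of $\xi^j$, $x$ and $y$, such that $(\delta_1\cdots\delta_N)^{-h}f$ extends to a holomorphic function of $z$ near $\Sigma$, of $|\theta_j-\alpha_j|<\sigma$ for $j\geq 1$, and of $|\delta_j|<\sigma$ for $j\geq 0$.
\end{lm}

\begin{proof}
We first vary one variable and keep the others real. All the bounds below are uniform in the other variables.

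The variable $\theta_j$, for $j\geq1$. By \eqref{twoways} and (L3),
\[
f=\bk{XR_j\,e^{i\theta_jL_0}\xi^j_{\delta_j}|y}=\bk{e^{i\theta_jL_0}L(\xi^j_{\delta_j})e^{-i\theta_jL_0}X\Psi_j\,|\,b_j^*y}.
\]
The first expression extends holomorphically to $\mathrm{Im}\,\theta_j>0$. The second extends to $\mathrm{Im}\,\theta_j<0$, since $b_j^*y$ has bounded energy. By Morera's theorem, $f$ is a bounded holomorphic function on $|\theta_j-\alpha_j|<\rho$.

The variable $z$. Let $R_0:\HH_0\to\MM$ be the product of all $N$ operators $L$. For $z\in S^1\setminus\bigcup\Gamma_j$ we have $f=\bk{R_0z^{L_0}x_{\delta_0}\Omega|y}$, which extends holomorphically to $\D$. On the other hand, $\bk{X\Psi|y}$ is a continuous function of $z\in S^1$. Its Fourier series contains no positive powers of $z$, because $y\in\MM^\flat$. So it extends holomorphically to $1<|z|\leq\infty$. Thus $f$ is a bounded holomorphic function on $\widehat{\mathbb C}\setminus\bigcup\Gamma_j$.

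The variables $\delta_j$. Let $\theta_j$ lie in a small closed disc in the upper half-plane. There \eqref{exp} shows that $\delta_j^{-h}f$ is holomorphic near $\delta_j=0$. By lemma \ref{continue}, it is holomorphic and bounded on a fixed disc $|\delta_j|\leq\delta''$ whenever $|\theta_j-\alpha_j|\leq\rho/2$. The same argument, with $h$ replaced by $0$, applies to $\delta_0$ for $z\in A_0$.

Now apply theorem \ref{cross} to all $2N+2$ variables, with the sets $A_0$, $[\alpha_j-\sigma,\alpha_j+\sigma]$ and $[\sigma/2,\sigma]$. The harmonic function for $z$ stays away from $1$ near $\Sigma$, and the others are as small as we like when $\sigma$ is small. This gives the extension. It agrees with $(\delta_1\cdots\delta_N)^{-h}f$ also for $0<\delta_j<\sigma/2$, since both are analytic in each $\delta_j$ separately.
\end{proof}

We now replace the bounded vectors by point insertions. Suppose that $\mathrm{Im}\,\theta_j>0$ and that the variables with other indices are real. By \eqref{exp}, the coefficient of $\delta_j^k$ in $f$ is then
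\[
\bk{XR_j\,e^{z_jL_{-1}}z_j^{L_0}G\zeta(k)|y},\qquad\zeta=\Delta^{1/4}\xi^j .
\]
The vectors $G\zeta(k)$ span $W$. So for each $u\in W$ there is a finite linear combination of such coefficients, for finitely many regular vectors, which equals $\bk{XR_je^{z_jL_{-1}}u|y}$. The weights in this combination are holomorphic in $\theta_j$.

By lemma \ref{joint} and the identity theorem, this combination is a holomorphic function of all remaining variables, depends only on $u$, and is linear in $u$. We say that it is obtained by \textbf{inserting $u$ at $z_j$}. Insertions at different points commute. In the same way, using the coefficients of $\delta_0$, we can insert $a\in V$ at $z$, which gives $\bk{R_0e^{zL_{-1}}a|y}$ for $z\in\D$.

Let $F_a(z)$ be the function obtained by inserting $a$ at $z$ and $u_1,\dots,u_N$ at $z_1,\dots,z_N$. For $a=\Omega$ it does not depend on $z$, and we denote it by $\Phi_y(u_1,\dots,u_N)$.

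\begin{lm}\label{ward}
Let $a\in V(d)$ with $d\geq1$. Then $F_a$ is holomorphic near $\Sigma$ and vanishes at $\infty$. For every $j$ and every $l\in\mathbb Z$,
\begin{equation}\label{residue}
\frac1{2\pi i}\oint_{\partial B_j}(z-z_j)^lF_a(z)\,dz=\Phi_y(u_1,\dots,a_{(l)}u_j,\dots,u_N).
\end{equation}
\end{lm}

\begin{proof}
Since $z^da=z^{L_0}G(G^{-1}a)$, the function $z^dF_a$ is a linear combination of coefficients of $\delta_0$ with constant weights. So it is holomorphic near $\Sigma$, including the point $\infty$. The formula $\bk{R_0e^{zL_{-1}}a|y}$ shows that $F_a$ has no pole at $0$. This proves the first claim.

By the identity theorem, it suffices to prove \eqref{residue} before making the insertions at the points $z_i$ with $i\neq j$. We may also assume that the variables with these indices are real and that $|z_j|<1$. Put $\psi=e^{z_jL_{-1}}u_j$ and $\chi=R_j^*y$. After inserting $u_j$, the function $f$ becomes
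\[
g(z,\delta_0)=\bk{XR_j\psi|y}=\bk{z^{L_0}\pi(x_{\delta_0})z^{-L_0}\psi|\chi}.
\]
The second equality holds for all $z\in S^1\setminus\bigcup_{i\neq j}\Gamma_i$.

Fix $|z_j|<r_0<1$. The first expression extends holomorphically to $|z|>1$ as before, and the second extends to $r_0<|z|<1$. So $g$ is bounded and holomorphic on $E=\{|z|>r_0\}\setminus\bigcup_{i\neq j}\Gamma_i$. On a small closed disc in $r_0<|z|<1$, formula \eqref{wf} with $r$ close to $1$ gives
\[
g(z,\delta_0)=\sum_m\delta_0^m\bk{Y(z^{L_0}Gv(m),z)\psi|\chi},\qquad v=\Delta^{1/4}x\Omega .
\]
By lemma \ref{continue}, $F_a$ extends holomorphically to $E$, and it equals $\bk{Y(a,z)\psi|\chi}$ on $r_0<|z|<1$.

For large $p$, the formal series
\[
(z-z_j)^pY(a,z)e^{z_jL_{-1}}u_j=e^{z_jL_{-1}}(z-z_j)^pY(a,z-z_j)u_j
\]
is a power series in $z$ and $z_j$. By \eqref{structure} it converges in $\HH$ for $|z_j|<|z|<1$, and hence on the whole bidisc. So $F_a$ extends holomorphically to $B_j\setminus\{z_j\}$, with Laurent expansion
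\[
F_a(z)=\sum_l(z-z_j)^{-l-1}\bk{e^{z_jL_{-1}}a_{(l)}u_j|\chi}.
\]
This is \eqref{residue}.
\end{proof}

\begin{thm}\label{growth}
If $\HH$ is irreducible and $C_1$-cofinite, and $D=\dim W/C_1(W)$, then
\[
\dim\End_\A(\HH^{\boxtimes N})\leq D^{2N}.
\]
\end{thm}

\begin{proof}
Set $\theta_j=\alpha_j$ for all $j\geq 1$, and let $a$ be homogeneous of positive weight. The function $F_a(z)/(z-z_i)$ is holomorphic on $\Sigma$ and is $O(z^{-2})$ at $\infty$. So the sum of its integrals over the circles $\partial B_j$ is zero. By \eqref{residue},
\[
\Phi_y(\dots,a_{(-1)}u_i,\dots)=-\sum_{j\neq i}\sum_{l\geq0}\frac{(-1)^l}{(z_j-z_i)^{l+1}}\,\Phi_y(\dots,a_{(l)}u_j,\dots).
\]
Every term on the right has smaller total weight than the left side.

Let $W_1$ be a graded complement of $C_1(W)$ in $W$, and suppose that $\Phi_y$ vanishes on $W_1^{\otimes N}$. By induction on the total weight, $\Phi_y=0$. Then for $x=1$ all Taylor coefficients in lemma \ref{joint} vanish. So $y\perp\Psi$ for all regular $\xi^j$, at any fixed $0<\delta_j<\sigma$. By (L1) and Gaussian approximation, these vectors $\Psi$ span a dense subspace of $\MM$. Hence $y=0$.

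Thus the antilinear map $y\mapsto\Phi_y|_{W_1^{\otimes N}}$ is injective, and $\dim\MM^\flat\leq D^N$. Now use \eqref{faithful}.
\end{proof}

\subsection{Moderate growth}

In this section $\HH$ is irreducible, but not necessarily ordinary. Let $J_+$ and $J_-$ be the intervals $s>0$ and $s<0$.

\begin{lm}\label{dichotomy}
Suppose that $\HH$ has infinite index. Then for at least one of the two signs, there is a dense set of vectors $\xi\in\HH(J_\pm)$ such that $Z(\xi_\delta)^*\to0$ strongly along some sequence $\delta\to0$.
\end{lm}

\begin{proof}
Step 1. Let $N_\pm=\pi(\A(J_\pm))$, with vacuum states $\omega_\pm$. By the Bisognano--Wichmann property, a reparametrization $\Lambda^{it}$ of the dilation group $U(m_\delta)$ implements the modular group of $\omega_+$ on $N_+$, and the inverse of that of $\omega_-$ on $N_-$. By Connes' theorem on spatial derivatives (\cite{Con80}, \cite{Tak02} section IX.3), there are normal faithful semifinite weights $\varphi_+$ on $N_-'$ and $\varphi_-$ on $N_+'$ with
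\[
d\varphi_+/d\omega_-=\Lambda=d\omega_+/d\varphi_- .
\]
The modular group of $\varphi_+$ is $\mathrm{Ad}\,\Lambda^{it}$. For $\xi\in\HH(J_+)\cap\Dom(\Lambda^{1/2})$ we have $\varphi_+(Z(\xi)Z(\xi)^*)=\|\Lambda^{1/2}\xi\|^2$. The corresponding statements hold for $\varphi_-$.

Suppose that both weights are finite. The restriction of $\varphi_+$ to the factor $N_+$ has the same modular group as $\omega_+$, so it equals $\varphi_+(1)\omega_+$. By Takesaki's theorem there is a conditional expectation $E:N_-'\to N_+$ with $\varphi_+=\varphi_+(1)\,\omega_+\circ E$. The dual operator-valued weight $E^{-1}$ is defined in \cite{Kos86} by
\[
d(\omega_+\circ E)/d\omega_-=d\omega_+/d(\omega_-\circ E^{-1}).
\]
So $\omega_-\circ E^{-1}=\varphi_+(1)\varphi_-$, and the index of $E$ is $E^{-1}(1)=\varphi_+(1)\varphi_-(1)<\infty$. This contradicts the hypothesis. By symmetry we may assume that $\varphi_+(1)=\infty$.

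Step 2. Let $\xi$ be the average of $\Lambda^{it}\xi_0$ against a Gaussian, where $\xi_0$ is a bounded vector for the interval $1<s<2$. Such vectors $\xi$ are dense. The operator $y=Z(\xi)Z(\xi)^*$ satisfies $\varphi_+(y)<\infty$, and hence $\varphi_+(y^2)<\infty$. Consider the means
\[
y^\pm_R=\frac1R\int_0^Ry_{e^{\pm t}}\,dt .
\]
By von Neumann's ergodic theorem, the images of $y_R^+$ and $y_R^-$ in the GNS space of $\varphi_+$ converge to the same vector as $R\to\infty$. The GNS map is closed and injective. So both means converge $\sigma$-weakly to one operator $y_\infty\geq0$. By lower semicontinuity, $\varphi_+(y_\infty)<\infty$.

The operator $Z(\xi)$ is a norm limit of intertwiners localized in compact subintervals of $J_+$. Using $y_R^-$, we see that $y_\infty$ commutes with $\pi(\A(J))$ whenever the closure of $J$ avoids $s=0$. Using $y_R^+$, the same holds whenever it avoids $s=\infty$. By additivity and irreducibility, $y_\infty$ is a scalar. Since $\varphi_+(1)=\infty$, this scalar is $0$.

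So for each $\psi\in\HH$, the function $t\mapsto\|Z(\xi_{e^{-t}})^*\psi\|^2$ has mean zero on $t>0$. As $\HH$ is separable, the required sequence exists.
\end{proof}

\begin{thm}\label{factorial}
If an irreducible representation $\HH$ has infinite index, then $\dim\End_\A(\HH^{\boxtimes N})\geq N!$ for all $N$.
\end{thm}

\begin{proof}
If lemma \ref{dichotomy} holds for $J_+$, choose $\xi\in\HH(J_+)$ as in the lemma, and let $\eta$ be a bounded vector for $-1<s<0$. Otherwise choose $\eta\in\HH(J_-)$ as in the lemma, and let $\xi$ be a bounded vector for $0<s<1$. By density we can arrange that $\bk{\xi|\eta}\neq0$.

In both cases $\xi$ is localized anticlockwise to $\eta$. All $\xi_\delta$ and $\eta_\delta$ with $\delta\leq1$ are localized in one arg-valued interval $J$. Moreover $Z(\xi_\delta)Z(\eta_\delta)^*\to0$ weakly along a sequence $\delta\to0$. All limits below are weak limits along this sequence.

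The operators $Z(\eta_\delta)^*Z(\xi_\delta)\in\A(J)$ are uniformly bounded. Applied to $\Omega$, they tend weakly to $\bk{\xi|\eta}\Omega$, because the dilations tend weakly to the projection onto $\mathbb C\Omega$. As $\Omega$ is separating, they tend to $\bk{\xi|\eta}$ $\sigma$-weakly. By (L1), on every representation we get
\begin{equation}\label{trace1}
L(\eta_\delta)^*L(\xi_\delta)\to\bk{\xi|\eta}.
\end{equation}

By (L2), on $\HH$ we have
\[
L(\eta_\delta)^*\,\BB^{-1}L(\xi_\delta)=R(\eta_\delta)^*L(\xi_\delta)=Z(\xi_\delta)Z(\eta_\delta)^*\to0 .
\]
Let $\chi$ be a bounded vector of $\HH^{\boxtimes(N-2)}$ localized clockwise to $J$. By (L1) and (L2), $R(\chi)$ intertwines this operator with the corresponding one on $\HH^{\boxtimes(N-1)}$. Since the ranges of the $R(\chi)$ span a dense subspace,
\begin{equation}\label{trace2}
L(\eta_\delta)^*(\BB^{-1}\otimes1)L(\xi_\delta)\to0\qquad\text{on }\HH^{\boxtimes(N-1)}.
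\end{equation}

Let $s_i$ be $\BB^{-1}$ acting on the $i$-th and $(i+1)$-th factors of $\HH^{\boxtimes N}$. Put $c_0=1$ and $c_j=s_1\cdots s_j$ for $j<N$, and let $\mathcal E=1\otimes\End_\A(\HH^{\boxtimes(N-1)})$. We claim that $c_0,\dots,c_{N-1}$ are linearly independent over $\mathcal E$, acting on the left.

Suppose that $\sum_ib_ic_i=0$ with $b_i\in\mathcal E$, and let $j$ be minimal with $b_j\neq0$. For $i>j$ the braid relations give
\[
c_ic_j^{-1}=s_{j+1}^{-1}\cdots s_2^{-1}\,c_i\in\mathcal E\,s_1\,\mathcal E .
\]
Multiply the relation on the right by $c_j^{-1}$, place it between $L(\eta_\delta)^*$ and $L(\xi_\delta)$, and pass to the limit. By naturality and \eqref{trace2}, the terms with $i>j$ disappear. By \eqref{trace1} we are left with $\bk{\xi|\eta}b_j=0$, a contradiction.

Hence $\dim\End_\A(\HH^{\boxtimes N})\geq N\dim\End_\A(\HH^{\boxtimes(N-1)})$, and the theorem follows by induction.
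\end{proof}

\section{The main theorem and applications}

\subsection{Equivalence of the finiteness conditions}

\begin{thm}\label{main}
Let $\A$ be a conformal net with VOA $V$, and let $\HH$ be an irreducible representation. Consider the following conditions:\\
(a) $\HH$ has finite index.\\
(b) $\dim\End_\A(\HH^{\boxtimes N})<N!$ for some $N$.\\
(c) $\HH$ is $C_1$-cofinite.\\
Conditions (a) and (b) are equivalent, and they imply that $\HH$ is ordinary. Condition (c) implies them, together with the inequality
\begin{equation}\label{nahm}
d(\HH)\leq\dim W/C_1(W).
\end{equation}
If $V$ is finitely strongly generated, all three conditions are equivalent.
\end{thm}

\begin{proof}
If (a) holds then $\dim\End_\A(\HH^{\boxtimes N})\leq d(\HH)^{2N}$, which gives (b). Theorem \ref{factorial} gives the converse. Theorem \ref{growth} shows that (c) implies (b). Theorems \ref{ordinary} and \ref{cofinite} give the remaining implications.

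For \eqref{nahm}, let $\Gamma$ be the matrix of fusion with $\HH$, acting on the $\ell^2$-space of the irreducible sectors of finite index. In a rigid $C^*$-tensor category with a unitary braiding, the norm of a fusion matrix equals the dimension of the object (\cite{LR97} section 5). So $\|\Gamma\|=d(\HH)$.

The fusion matrices generate a commutative $C^*$-algebra. The class $e$ of the vacuum is cyclic for it, and hence separating. Therefore $\|\Gamma\|=\lim_N\|\Gamma^Ne\|^{1/N}$. Finally $\|\Gamma^Ne\|^2=\dim\End_\A(\HH^{\boxtimes N})$, and theorem \ref{growth} applies.
\end{proof}

The implications between (a) and (c), and the inequality \eqref{nahm}, extend to reducible representations. Indeed, a representation has finite index exactly when it is a finite sum of irreducible ones of finite index. An ordinary representation is a direct sum of irreducible ones, and each summand contributes at least $1$ to $\dim W/C_1(W)$.

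We next show that the hypothesis on $V$ can be read off from the conclusion.

\begin{pp}\label{necessary}
Let $\mathcal B$ be the subnet of $\A\otimes\A$ fixed by the flip. Then $V$ is finitely strongly generated if and only if every finite-index representation of $\mathcal B$ is $C_1$-cofinite.
\end{pp}

\begin{proof}
The VOA of $\mathcal B$ is the symmetric part of $V\otimes V$ \cite{CKLW18}. A finite orbifold of a simple finitely strongly generated VOA of CFT type is finitely strongly generated \cite{Rie26}. So one direction follows from theorem \ref{main}.

Conversely, the antisymmetric part $W$ of $V\otimes V$ is the module of a representation of $\mathcal B$ of index $1$. Let $V_+$ be the sum of the spaces $V(d)$ with $d\geq 1$. Let $C\subset V_+$ be spanned by all $a_{(-1)}b$ and $L_{-1}a$ with $a,b\in V_+$. A graded complement of $C$ in $V_+$ strongly generates $V$ \cite{Li99}.

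For $u,u'\in(V\otimes V)_+$, the components of $u_{(-1)}u'$ in $V\otimes\Omega$ and in $\Omega\otimes V$ lie in $C\otimes\Omega$ and $\Omega\otimes C$. This follows from the formula for $(a\otimes b)_{(-1)}$ used in theorem \ref{cofinite}. So if $v\in V_+$ is orthogonal to $C$, then $v\otimes\Omega-\Omega\otimes v$ is orthogonal to $C_1(W)$. Hence $\dim V_+/C\leq\dim W/C_1(W)<\infty$.
\end{proof}

\subsection{Fusion products and subnets}

Representations of finite index are closed under Connes fusion and have duals \cite{Lon89}. So theorem \ref{main} has the following consequence.

\begin{co}
If $V$ is finitely strongly generated, the $C_1$-cofinite representations of $\A$ are exactly the dualizable objects of its representation category. In particular, they form a rigid braided $C^*$-tensor category under Connes fusion.
\end{co}

\begin{co}
Let $\mathcal B\subset\A$ be an inclusion of conformal nets with the same stress-energy tensor. If $V$ is $C_1$-cofinite as a module over the VOA of $\mathcal B$, then $[\A:\mathcal B]<\infty$. The converse holds if the VOA of $\mathcal B$ is finitely strongly generated.
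\end{co}

\begin{proof}
As a representation of $\mathcal B$, the space $\HH_0$ is ordinary, and its module is $V$. By Haag duality for $\A$, both steps of the tower $\mathcal B(I)\subset\A(I)\subset\mathcal B(I^c)'$ have index $[\A:\mathcal B]$. So this representation has finite index exactly when the subnet does. Now apply theorem \ref{main}.
\end{proof}

\subsection{Virasoro nets}

The last corollary removes the restrictions on $c$ and $h$ in the theorem of \cite{Car04} recalled in the introduction.

\begin{co}
Let $c>1$. Every irreducible representation of the Virasoro net of central charge $c$, other than the vacuum representation, has infinite index. Consequently this net has no proper local extension of compact type, that is, none whose vacuum sector restricts to a direct sum of representations of finite index.
\end{co}

\begin{proof}
The Virasoro VOA is strongly generated by its conformal vector. So by theorem \ref{main}, an irreducible representation of finite index has a $C_1$-cofinite unitary module $W$. This module is a direct sum of irreducible modules $L(c,h)$.

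If $c>1$ and $h>0$, the Kac determinant formula shows that $L(c,h)$ is a Verma module. Its quotient by $C_1$ is then freely generated by the lowest weight vector over $\mathbb C[L_{-1}]$, and so is infinite-dimensional. Therefore $h=0$. The representation thus contains a M\"obius invariant vector, so it is the vacuum representation.

In a local extension the vacuum representation occurs only once. This proves the second claim.
\end{proof}

\end{document}
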